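\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{coro}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\ext}{ext}
\DeclareMathOperator{\rk}{rk}
\newcommand{\mo}{\mathcal{O}}
\newcommand{\ra}{\rightarrow}

\begin{document}

\title{Determinant line bundles on moduli spaces of vector bundles on curves and continued fractions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{flushleft}\textbf{Abstract:}
Let $M$ be the moduli space of semistable bundles of rank $r\geq2$ with fixed determinant of degree $d$ on a smooth complex projective curve of genus $g\geq 2$, and let $\Theta$ be the ample generator of its Picard group. Write the distance from $d/r$ to the nearest integer as a continued fraction $[0;a_1,\ldots,a_\ell]$, and put $\sigma=\sum(a_i+2)$. For $r$ and $d$ coprime, we prove that $\Theta^k$ is globally generated for $k\geq\sigma$ and very ample for $k\geq2\sigma$. Hence for almost all $d$ prime to $r$ a power of order $\log r\log\log r$ suffices, on every curve. The bounds of Popa--Roth and Esteves--Popa are quadratic in $r$, and the bound conjectured by Popa is linear. We also treat the other non-integral slopes, and we obtain a bound for the null cone of rectangular matrices. The main tool is an inequality of Clifford type for homomorphisms between sheaves of nearby slopes.
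\end{flushleft}

\section{Introduction}

A basic problem on generalized theta functions is to find the level from which they map the moduli space of vector bundles to projective space, and the level from which they embed it (see the surveys \cite{Bea} and \cite{Pop2}).

Let $C$ be a smooth complex projective curve of genus $g\geq2$, and let $\Lambda$ be a line bundle of degree $d$. Let $M=SU_C(r,\Lambda)$ be the moduli space of semistable bundles of rank $r$ and determinant $\Lambda$. Its Picard group is generated by an ample determinant line bundle $\Theta$ \cite{DN}. A bundle $F$ with $\chi(F,E)=0$ for $E\in M$ defines a section $\theta_F$ of a power of $\Theta$, whose zero set is
\begin{equation}\label{div}
\{E\in M\mid \Hom(F,E)\neq0\}.
\end{equation}
The exponent is proportional to the rank of $F$. Faltings \cite{Fal} showed that for each $E\in M$ some $F$ has $\Hom(F,E)=0$. Raynaud's examples \cite{Ray} show that the smallest possible rank does not always suffice.

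Le Potier \cite{LP} gave an effective bound depending on $r$ and $g$, by counting the bundles $F$ that map onto a subsheaf of $E$. Popa \cite{Pop1} removed the dependence on the genus. Popa and Roth \cite{PR} proved that $\Theta^k$ is globally generated for $k\geq r^2/4$. Esteves and Popa \cite{EP} proved that it embeds the stable locus for $k\geq r^2+r$. Popa conjectured that $k\geq r-1$ is enough for global generation (see \cite{Pop2}). In the analogous problem for tuples of square matrices, a linear bound was proved by Derksen and Makam \cite{DM1}.

In this paper we show that for most degrees the level needed is far below any linear bound. Suppose that $d/r$ is not an integer. Write its distance to the nearest integer as $[0;a_1,\ldots,a_\ell]$ with $a_\ell\geq2$, and put
\begin{equation}\label{sigma}
\sigma=\sigma(d/r)=\sum_{i=1}^{\ell}(a_i+2).
\end{equation}
For $r$ and $d$ coprime we prove (Theorems \ref{free} and \ref{va})
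\begin{equation}\label{main}
\begin{aligned}
&\Theta^k\text{ is globally generated for }k\geq\sigma,\\
&\Theta^k\text{ is very ample for }k\geq2\sigma.
\end{aligned}
\end{equation}
As $r\ra\infty$, almost all $d$ prime to $r$ satisfy $\sigma\sim\frac{12}{\pi^2}\log r\log\log r$. If $h=\gcd(r,d)$ is arbitrary, the bound for global generation becomes $(\sigma-1)h+h^2/4$. So the quadratic term involves only the common factor of the rank and the degree.

We do not determine the optimal level. In particular we do not decide whether $\Theta$ itself is always very ample in the coprime case. When $d/r$ is very close to a fraction with small denominator, for instance when $d=2$, the bounds (\ref{main}) are only linear in $r$.

We keep the strategy of \cite{LP,Pop1,PR}, which reduces the problem to bounding families of subsheaves $E'\subset E$. The bound of Mukai--Sakai \cite{MS} and Popa--Roth for such a family contains the term $\rk E'\cdot\rk(E/E')$, and this is the source of $r^2/4$. Our new ingredient (Theorem \ref{cliff}) removes that term. In the coprime case it gives
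\begin{equation}\label{quot}
\dim\Hom(E',E/E')\leq(\sigma-1)\,(d\rk E'-r\deg E').
\end{equation}
The proof cuts a pair of sheaves along kernels and images, and controls the process with a function that is concave in each variable separately. We borrow the use of such functions from Burkholder's work on martingale transforms \cite{Bur}, although no probability is needed here.

The paper is organized as follows. Section 2 fixes the notation and recalls the theta sections. Section 3 proves the inequality for homomorphisms. Section 4 contains the main results in four subsections, on general bundles, global generation, very ampleness and rectangular matrices. The facts we need on continued fractions are proved in the Appendix.

\section{Preliminaries}

All sheaves on $C$ are coherent. We write $\hom$ and $\ext^1$ for the dimensions of $\Hom$ and $\Ext^1$. For a real number $x$, put $x_+=\max(x,0)$ and $x_-=\max(-x,0)$, and let $\|x\|$ be the distance from $x$ to $\mathbb Z$.

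We fix a rational number $\mu=d_0/r_0$ in lowest terms, with $r_0\geq2$, and define $\sigma=\sigma(\mu)$ by (\ref{sigma}). Note that $\sigma(\mu)=\sigma(-\mu)=\sigma(\mu+1)$. Let $p_j/q_j$, for $0\leq j\leq\ell$, be the convergents of $\|\mu\|$, and put $\delta_j=\big|q_j\|\mu\|-p_j\big|$. Then
\[1=q_0<q_1<\cdots<q_\ell=r_0,\qquad \delta_0>\delta_1>\cdots>\delta_\ell=0.\]
By Appendix A we have
\begin{equation}\label{best}
\|n\mu\|\geq\delta_j\quad\text{for }0\leq j<\ell\text{ and all integers }0<n<q_{j+1},
\end{equation}
\begin{equation}\label{sum}
1+\sum_{j=0}^{\ell-1}\frac1{q_j\delta_j}\leq\sigma-1.
\end{equation}

The slope of a nonzero sheaf $N$ is denoted by $\mu(N)$. It is $+\infty$ if $N$ is torsion, and the torsion subsheaf counts as a Harder--Narasimhan factor. We put
\[e(N)=\deg N-\mu\rk N\in\tfrac1{r_0}\mathbb Z,\]
\[e^+(N)=\max_{N'\subset N}e(N'),\qquad e^-(N)=\max_{N'\subset N}\big(-e(N/N')\big).\]
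If $N_i$ are the Harder--Narasimhan factors of $N$, then those of slope $>\mu$ form a subsheaf and those of slope $<\mu$ form a quotient. Hence
\begin{equation}\label{hn}
\sum_i e(N_i)_+\leq e^+(N),\qquad \sum_ie(N_i)_-\leq e^-(N).
\end{equation}

We say that a vector bundle $F$ has \emph{level} $k\geq1$ if it has rank $kr_0$ and slope $\mu-g+1$. By Riemann--Roch, such a bundle satisfies
\begin{equation}\label{rr}
\chi(F,N)=kr_0\,e(N)\quad\text{for every sheaf }N.
\end{equation}
Let $M=SU_C(r,\Lambda)$, with $r=hr_0$ and $\deg\Lambda=hd_0$. In a family of pairs $(F,E)$ with $\chi(F,E)=0$, the complex $R\Hom(F,E)$ is locally represented by a square matrix of functions, compatibly with base change. By Dr\'ezet and Narasimhan \cite{DN}, for a fixed $F$ of level $k$ the determinant of this matrix defines a section $\theta_F\in H^0(M,\Theta^k)$ with zero set (\ref{div}). The bundle $F$ need not be semistable.

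A family of bundles over a smooth irreducible variety is \emph{complete} if its Kodaira--Spencer map is surjective at every point. Every bundle on $C$ belongs to a complete family, for instance an open subset of a Quot scheme. A property holds for a \emph{general} bundle of given rank and degree if it holds on a dense open subset of every complete family of such bundles.

\section{Homomorphisms between sheaves of nearby slopes}

\begin{thm}\label{cliff}
Let $A$ be a vector bundle of rank $a$, and let $B$ be a sheaf of rank $b$. Then
\[\hom(A,B)\leq(\sigma-1)\big(a\,e^+(B)+b\,e^-(A)\big)+\frac{ab}{r_0^2}.\]
\end{thm}

We will use the theorem in the following form.

\begin{coro}\label{sub}
Let $G$ be a semistable bundle of rank $\rho$ and slope at most $\mu$. For every subsheaf $G'\subset G$,
\[\hom(G',G/G')\leq(\sigma-1)\,\rho\,|e(G')|+\frac{\rho^2}{4r_0^2}.\]
\end{coro}
\begin{proof}
Every subsheaf of $G$ has $e\leq0$. So for $G_1\subset G'\subset G_2\subset G$, both $-e(G'/G_1)$ and $e(G_2/G')$ are at most $|e(G')|$. Apply Theorem \ref{cliff} with $a+b=\rho$.
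\end{proof}

For $\rho=r_0$ the last term is $1/4$, and we obtain (\ref{quot}) because both of its sides are integers.

To prove the theorem we introduce an auxiliary function. For sheaves $A,B$ of ranks $a,b$, and for $0\leq j<\ell$, put
\begin{equation}\label{phij}
\Phi_j(A,B)=\frac{ab}{q_j^2}-\Big(\frac a{q_j}+\frac{e(A)}{\delta_j}\Big)_+\Big(\frac b{q_j}-\frac{e(B)}{\delta_j}\Big)_+,
\end{equation}
\begin{equation}\label{phi}
\Phi(A,B)=a\,e(B)-b\,e(A)+\sum_{j=0}^{\ell-1}\Phi_j(A,B)+\frac{ab}{r_0^2}.
\end{equation}

\begin{lemma}\label{pot}
$1.$ If $0\ra B'\ra B\ra B''\ra0$ is exact, then
\[\Phi(A,B)\geq\Phi(A,B')+\Phi(A,B'').\]
The same holds for exact sequences in the first variable.

\noindent In the remaining statements $A$ is a nonzero vector bundle.

$2.$ If $B$ is torsion, then $\Phi(A,B)=\hom(A,B)$.

$3.$ $\Phi(A,A)\geq1$.

$4.$ $\Phi(A,B)\leq(\sigma-1)\big(a\,e(B)_++b\,e(A)_-\big)+ab/r_0^2$.
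\end{lemma}
\begin{proof}
Rank and $e$ are additive, and the function $x\mapsto x_+$ is nonnegative and subadditive. This gives Statement 1.

If $B$ is torsion, then $e(B)$ is its length, and all the $\Phi_j(A,B)$ vanish. So $\Phi(A,B)=a\,e(B)=\hom(A,B)$. This proves Statement 2, and also Statement 4 when $b=0$.

Now let $b>0$. With
\[x=\frac{q_j\,e(A)}{a\,\delta_j},\qquad y=\frac{q_j\,e(B)}{b\,\delta_j},\]
we have
\begin{equation}\label{xy}
\Phi_j(A,B)=\frac{ab}{q_j^2}\big(1-(1+x)_+(1-y)_+\big).
\end{equation}
Since $(1+x)_+(1-x)_+=(1-x^2)_+$, it follows that
\[\Phi_j(A,A)=\min\Big(\frac{a^2}{q_j^2},\frac{e(A)^2}{\delta_j^2}\Big)\geq0.\]
If $a\geq r_0$, then the last term of $\Phi(A,A)$ in (\ref{phi}) is at least $1$. Otherwise choose $j$ with $q_j\leq a<q_{j+1}$. Then $|e(A)|\geq\|a\mu\|\geq\delta_j$ by (\ref{best}), so $\Phi_j(A,A)\geq1$. This proves Statement 3.

Finally, $1-uv\leq(1-u)+(1-v)$ for $u,v\in[0,1]$. Take $u=(1-x_-)_+$ and $v=(1-y_+)_+$. Since $u\leq(1+x)_+$ and $v\leq(1-y)_+$, we get
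\[1-(1+x)_+(1-y)_+\leq x_-+y_+.\]
By (\ref{xy}),
\[\Phi_j(A,B)\leq\frac{a\,e(B)_++b\,e(A)_-}{q_j\delta_j}.\]
Statement 4 now follows from (\ref{phi}) and (\ref{sum}).
\end{proof}

We call a pair $(A,B)$ \emph{ordered} if $A$ is a vector bundle and each Harder--Narasimhan slope of $A$ is at most each Harder--Narasimhan slope of $B$.

\begin{prop}\label{ord}
If $(A,B)$ is ordered, then $\hom(A,B)\leq\Phi(A,B)$.
\end{prop}
\begin{proof}
We use induction on $a+b$. Both sides vanish if $A$ or $B$ is zero. In each variable, $\hom$ is subadditive on exact sequences and $\Phi$ is superadditive. So the inequality holds for $(A,B)$ as soon as it holds for all pairs of factors of some filtrations of $A$ and $B$.

Refine the Harder--Narasimhan filtrations by Jordan--H\"older filtrations. The torsion factor of $B$ is covered by Statement 2 of Lemma \ref{pot}. We may therefore assume that $A$ and $B$ are stable bundles with $\mu(A)\leq\mu(B)$.

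In this case $x\leq y$ in (\ref{xy}), so
\[(1+x)_+(1-y)_+\leq(1-y^2)_+\leq1.\]
Also $a\,e(B)-b\,e(A)=ab(\mu(B)-\mu(A))\geq0$. Hence $\Phi(A,B)\geq0$, and we may assume that there is a nonzero map $f:A\ra B$. Let $N$ be its image, and let $n\geq1$ be the rank of $N$.

Suppose that $n<b$. The sheaf $N$ is a quotient of $A$, so its Harder--Narasimhan slopes are at least $\mu(A)$. Those of $B/N$ are at least $\mu(B)$. So $(A,N)$ and $(A,B/N)$ are ordered pairs of smaller total rank, and we conclude by induction.

Suppose that $n<a$. The Harder--Narasimhan slopes of $\ker f$ are at most $\mu(A)$, and those of $N\subset B$ are at most $\mu(B)$. So $(\ker f,B)$ and $(N,B)$ are ordered pairs of smaller total rank, and again we conclude by induction.

In the remaining case $n=a=b$. Then $f$ is injective and its cokernel $Z$ is torsion. A stable bundle is simple, so Lemma \ref{pot} gives
\[\hom(A,B)\leq1+\hom(A,Z)\leq\Phi(A,A)+\Phi(A,Z)\leq\Phi(A,B).\qedhere\]
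\end{proof}

\begin{proof}[Proof of Theorem \ref{cliff}]
Let $A_i$ and $B_j$ be the Harder--Narasimhan factors of $A$ and $B$. We claim that
\[\hom(A_i,B_j)\leq(\sigma-1)\big(\rk A_i\cdot e(B_j)_++\rk B_j\cdot e(A_i)_-\big)+\frac{\rk A_i\rk B_j}{r_0^2}.\]
If $\mu(A_i)>\mu(B_j)$, then the left side is zero. Otherwise the claim follows from Proposition \ref{ord} and Statement 4 of Lemma \ref{pot}. Now sum over $i$ and $j$, and use (\ref{hn}).
\end{proof}

\begin{rem}\label{sharp}
The factor $\sigma-1$ in (\ref{quot}) cannot be replaced by an absolute constant. Let $d=1$, so that $\sigma-1=r+1$, and let $g\geq r-1$. Take $r-1$ independent classes in $H^1(\Lambda^{-1})$, and form the extension
\[0\ra\mo_C^{\,r-1}\ra E\ra\Lambda\ra0.\]
A subsheaf of $E$ of positive degree must surject onto $\Lambda$, with kernel a direct summand of $\mo_C^{\,r-1}$. The independence of the classes forces this summand to be all of $\mo_C^{\,r-1}$. So $E$ is stable. For $E'=\mo_C\subset\mo_C^{\,r-1}$, we have $d\rk E'-r\deg E'=1$ and $\hom(E',E/E')\geq r-2$.
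\end{rem}

\section{Main results}

\subsection{Maps from a general bundle}

\begin{thm}\label{van}
Let $E$ be a semistable bundle of rank $\rho$ and slope at most $\mu$. If
\[k\geq(\sigma-1)\frac{\rho}{r_0}+\frac{\rho^2}{4r_0^2},\]
then $\Hom(F,E)=0$ for a general bundle $F$ of level $k$.
\end{thm}

Hirschowitz proved that the tensor product of two general bundles is non-special (see \cite{RT}). The theorem allows one of the factors to be any semistable bundle.

\begin{coro}
Let $E$ be a semistable bundle of rank $\rho$. Let $s\geq2$ and $f$ be coprime integers with $s\geq\sigma(f/s)\,\rho$. For a general bundle $W$ of rank $s$ and degree $f$, either $H^0(E\otimes W)=0$ or $H^1(E\otimes W)=0$.
\end{coro}
\begin{proof}
By Serre duality we may replace $(E,W)$ by $(E^\vee\otimes\omega_C,W^\vee)$, and so assume that $\chi(E\otimes W)\leq0$. Take $\mu=g-1-f/s$. Then $r_0=s$, the slope of $E$ is at most $\mu$, and $W^\vee$ has level $1$. As $\rho\leq s/\sigma$, the hypothesis of Theorem \ref{van} holds for $k=1$.
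\end{proof}

The proof of the theorem needs a lemma. It is an infinitesimal form of the dimension count in \cite{LP,Pop1}; compare also \cite{Sch}.

\begin{lemma}\label{def}
Let $(F_t)_{t\in T}$ be a family of bundles over a smooth irreducible variety. Assume that the image of the Kodaira--Spencer map has codimension at most $c$ at every point. Let $G$ be a vector bundle. For general $t\in T$ and general $\varphi\in\Hom(F_t,G)$, the image $G'$ of $\varphi$ satisfies
\[\ext^1(F_t,G')\leq\hom(G',G/G')+c.\]
\end{lemma}
\begin{proof}
After shrinking $T$, the spaces $\Hom(F_t,G)$ form a vector bundle $H\ra T$. The projection is smooth, so the family pulled back to $H$ satisfies the same hypothesis. Over a dense open subset of $H$, the cokernel of the tautological map is flat. Over this subset the images form a flat family of subsheaves of $G$.

Let $(t,\varphi)$ be a point of this subset, put $F=F_t$, and regard $\varphi$ as a surjection $F\ra G'$. A tangent vector $\xi$ at this point gives a first order deformation $F_\xi$ of $F$, a first order deformation $G'_\xi$ of $G'$ inside $G$, and a map $F_\xi\ra G'_\xi$ extending $\varphi$. This map is a morphism between self-extensions, so
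\[\varphi_*[F_\xi]=\varphi^*[G'_\xi]\quad\text{in }\Ext^1(F,G').\]
Since $G'_\xi$ is a deformation inside the fixed sheaf $G$, its class lies in the image of the connecting map $\Hom(G',G/G')\ra\Ext^1(G',G')$. Hence, as $\xi$ varies, the right side stays in a subspace of dimension at most $\hom(G',G/G')$.

On the other hand $\varphi_*:\Ext^1(F,F)\ra\Ext^1(F,G')$ is surjective, because $\Ext^2$ vanishes on a curve. So the left side fills a subspace of codimension at most $c$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{van}]
The Jordan--H\"older factors of $E$ satisfy the same hypothesis, so we may assume that $E$ is stable. If the conclusion fails for some complete family, then by semicontinuity every member $F$ of that family has $\Hom(F,E)\neq0$. Lemma \ref{def} with $c=0$ gives a member $F$ and a nonzero map $F\ra E$ whose image $E'$ satisfies
\[\ext^1(F,E')\leq\hom(E',E/E').\]
Put $m=-r_0\,e(E')$, which is a nonnegative integer. By (\ref{rr}), $\ext^1(F,E')=\hom(F,E')+km$. Hence
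\begin{equation}\label{count}
1+km\leq\hom(E',E/E').
\end{equation}
If $m=0$, then $E'=E$ by stability, and (\ref{count}) fails. If $m\geq1$, then Corollary \ref{sub} gives
\[\hom(E',E/E')\leq(\sigma-1)\frac{\rho}{r_0}\,m+\frac{\rho^2}{4r_0^2}\leq km,\]
which also contradicts (\ref{count}).
\end{proof}

\subsection{Global generation}

Let $M=SU_C(r,\Lambda)$, with $d=\deg\Lambda$ not divisible by $r$. Put $\mu=d/r$ and $h=\gcd(r,d)$.

\begin{thm}\label{free}
If $k\geq(\sigma-1)h+h^2/4$, then the sections $\theta_F$ generate $\Theta^k$. In particular, if $r$ and $d$ are coprime, then $\Theta^k$ is globally generated for all $k\geq\sigma$.
\end{thm}
\begin{proof}
Let $E$ represent a point of $M$. Theorem \ref{van} with $\rho=hr_0$ gives a bundle $F$ of level $k$ with $\Hom(F,E)=0$. The section $\theta_F$ does not vanish at this point.
\end{proof}

\subsection{Very ampleness}

We keep the notation of the previous subsection.

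\begin{thm}\label{va}
If $k>2(\sigma-1)h+h^2$, then the morphism defined by $\Theta^k$ is injective and immersive on the stable locus of $M$. In particular, if $r$ and $d$ are coprime, then $\Theta^k$ is very ample for all $k\geq2\sigma$.
\end{thm}

\begin{example}
Let $f_n$ be the Fibonacci numbers, and take $r=f_{n+2}$ and $d=f_n$ with $n\geq3$. Then $d/r=[0;2,1,\ldots,1,2]$ with $n-3$ ones, so $\sigma=3n-1$. For $(r,d)=(987,377)$, on every curve, $\Theta^{41}$ is globally generated and $\Theta^{82}$ is very ample.
\end{example}

Let $S(d/r)$ be the sum of the partial quotients of $d/r\in(0,1)$. We use the following law of large numbers, due to Rukavishnikova \cite{Ruk} and sharpened in \cite{ABH}. For each $\varepsilon>0$, the proportion of $d\in(\mathbb Z/r)^\times$ with
\[\Big|\frac{S(d/r)}{\log r\log\log r}-\frac{12}{\pi^2}\Big|>\varepsilon\]
tends to $0$ as $r\ra\infty$. Replacing $d$ by $r-d$ does not change $S$, so $\sigma=S+2\ell$. Since $\ell=O(\log r)$, we obtain the following.

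\begin{coro}\label{most}
Let $\varepsilon>0$. For a proportion of the classes $d\in(\mathbb Z/r)^\times$ that tends to $1$ as $r\ra\infty$, the following holds for every curve $C$ of genus at least $2$ and every $\Lambda$ of degree $d$. The line bundle $\Theta^k$ on $SU_C(r,\Lambda)$ is globally generated for
\[k\geq\Big(\frac{12}{\pi^2}+\varepsilon\Big)\log r\log\log r,\]
and it is very ample for $k$ at least twice this number.
\end{coro}

Appendix B gives an elementary proof of the same statement with $O(\log^3r)$ in place of this bound.

We now prepare the proof of Theorem \ref{va}. Fix $k$ as in the theorem, and fix a stable bundle $E\in M$. Since $kr_0>r$, there is a bundle of level $k$ of the form $E\oplus F'$. Put it in a complete family $(F_t)_{t\in T}$. The locus where $\Hom(F_t,E)\neq0$ is locally the zero set of one determinant. It is nonempty by construction, and it is not all of $T$ by Theorem \ref{van}. So it has pure codimension one.

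Let $D$ be the smooth locus of one of its irreducible components, taken with the reduced structure. For the family restricted to $D$, the image of the Kodaira--Spencer map has codimension at most $1$.

Semistable bundles of slope $\mu$ form an abelian category, whose simple objects are the stable ones. Below, ``subobject'' refers to this category.

\begin{lemma}\label{two}
Let $0\ra E\ra G\ra E_1\ra0$ be an extension, possibly split, with $E_1\in M$ stable. For general $t\in D$, the image of a general map $F_t\ra G$ is a proper subobject of $G$.
\end{lemma}
\begin{proof}
Put $F=F_t$, and let $G'$ be the image. It is nonzero because $\Hom(F,E)\neq0$. Put $m=-r_0\,e(G')\geq0$. Lemma \ref{def} with $c=1$, together with (\ref{rr}), gives
\begin{equation}\label{count2}
\hom(F,G')+km\leq\hom(G',G/G')+1.
\end{equation}
By Corollary \ref{sub} with $\rho=2hr_0$, it follows that
\[km\leq2(\sigma-1)h\,m+h^2.\]
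Since $m$ is an integer, the hypothesis on $k$ forces $m=0$. So $G'$ is a subobject.

Suppose that $G'=G$. Then (\ref{count2}) gives $\hom(F,G)\leq1$. But a surjection $F\ra G$ and a nonzero map $F\ra E\subset G$ are linearly independent. Hence $G'\neq G$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{va}]
By Theorem \ref{free}, the line bundle $\Theta^k$ defines a morphism. For every $t\in D$, the section $\theta_{F_t}$ vanishes at $E$. We apply Lemma \ref{two} three times, with $F=F_t$ and $t\in D$ general.

First let $E_1\not\simeq E$ be stable, and take $G=E\oplus E_1$. The only nonzero proper subobjects of $G$ are $E$ and $E_1$. If $\Hom(F,E_1)\neq0$, then both components of a general map $F\ra G$ are nonzero, which contradicts the lemma. So $\theta_F$ vanishes at $E$ and does not vanish at $E_1$. This proves injectivity.

Next take $G=E\otimes\mathbb C^2$. Its nonzero proper subobjects are the bundles $E\otimes L$, for lines $L\subset\mathbb C^2$. So the two components of a general map $F\ra G$ are linearly dependent. Hence $\hom(F,E)=\ext^1(F,E)=1$.

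Finally let $v$ be a nonzero tangent vector to $M$ at $E$. It is a nonzero traceless class in $\Ext^1(E,E)$. Let $G$ be the corresponding nonsplit extension, viewed as a family over $\mathbb C[\epsilon]$ with $\epsilon^2=0$. The only nonzero proper subobject of $G$ is $E$. So the lemma gives $\Hom(F,G)=\Hom(F,E)$, which has dimension $1$.

Since $\hom(F,E)=\ext^1(F,E)=1$, the complex $R\Hom(F,G)$ is represented over $\mathbb C[\epsilon]$ by a $1\times1$ matrix $(\lambda\epsilon)$. Up to a unit, $\lambda\epsilon$ is the pull-back of $\theta_F$. The kernel of this matrix has dimension $1$, so $\lambda\neq0$. Thus $\theta_F$ vanishes at $E$ and has nonzero derivative along $v$. This proves that the morphism is immersive at $E$.

If $h=1$, then $M$ is projective and all its points are stable, so the morphism is a closed embedding.
\end{proof}

\subsection{Rectangular matrices}

Let $p,q$ be coprime positive integers, and let $SL_p\times SL_q$ act on $m$-tuples of linear maps $\mathbb C^p\ra\mathbb C^q$. The degrees of the homogeneous invariants are multiples of $pq$. The null cone is the common zero set of those of positive degree. For $pq>1$, the results of Derksen and Makam \cite{DM1,DM2} show that it is cut out by the invariants of degree $kpq$ when $k\geq pq-1$.

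\begin{thm}
For every $m$ and every $k\geq\sigma\big(p/(p+q)\big)$, the null cone is the common zero set of the invariants of degree $kpq$.
\end{thm}
\begin{proof}
We work with representations $N=(N_1\rightrightarrows N_2)$ of the Kronecker quiver with $m$ arrows. Put $n_i=\dim N_i$ and
\[\rk N=n_1+n_2,\qquad\deg N=n_1,\qquad\mu=\frac p{p+q}.\]
Then $r_0=p+q$ and $r_0\,e(N)=qn_1-pn_2$. By King's criterion \cite{Kin}, a tuple $V$ outside the null cone is a semistable representation of slope $\mu$. It is stable, because $p$ and $q$ are coprime. The common kernel of its arrows is zero, so $p\leq mq$.

The proofs of Theorem \ref{cliff} and Corollary \ref{sub} apply to this category. Indeed, it has Harder--Narasimhan and Jordan--H\"older filtrations, and its stable objects have only scalar endomorphisms. Every nonzero object has positive rank, so no torsion objects occur.

Let $T$ be the affine space of representations $F$ of dimension $(kq,\,k(mq-p))$. It is a complete family, and
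\[\chi(F,N)=kq\,n_1+k(mq-p)n_2-mkq\,n_2=kr_0\,e(N).\]
Since $\Ext^2$ vanishes for representations of a quiver, the proofs of Lemma \ref{def} and Theorem \ref{van} apply as well, with $\rho=r_0$. They give $F\in T$ with $\Hom(F,V)=0$.

This means that the standard linear map
\[\Hom(F_1,V_1)\oplus\Hom(F_2,V_2)\ra\Hom(F_1,V_2)^{m},\]
whose kernel is $\Hom(F,V)$, is an isomorphism. As a function of $V$, its determinant is a semi-invariant of weight $\det_1^{-kq}\det_2^{kp}$. So it is an invariant of degree $kpq$ that does not vanish at $V$.
\end{proof}

\section*{Appendix}

\subsection*{A.}
We prove the classical facts (\ref{best}) and (\ref{sum}). Put $\alpha=\|\mu\|$, so that $\|n\mu\|=\|n\alpha\|$ for all integers $n$. Put $q_{-1}=0$. Recall that
\[q_{j+1}=a_{j+1}q_j+q_{j-1},\quad p_{j+1}q_j-p_jq_{j+1}=(-1)^j,\quad q_j\alpha-p_j=(-1)^j\delta_j.\]

Let $0<n<q_{j+1}$ and $z\in\mathbb Z$. Write $(n,z)=u(q_j,p_j)+v(q_{j+1},p_{j+1})$ with integers $u,v$. The bounds on $n$ force $u\neq0$ and $uv\leq0$. Hence
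\[|n\alpha-z|=|u|\delta_j+|v|\delta_{j+1}\geq\delta_j.\]
This proves (\ref{best}).

The same relations give $q_{j+1}\delta_j+q_j\delta_{j+1}=1$. Therefore
\[\frac1{q_j\delta_j}=a_{j+1}+\frac{q_{j-1}}{q_j}+\frac{\delta_{j+1}}{\delta_j}.\]
Each of the two fractions on the right is at most $1$. The first vanishes for $j=0$, and the second vanishes for $j=\ell-1$. So the sum over $0\leq j<\ell$ is at most $\sigma-2$. This proves (\ref{sum}).

\subsection*{B.}
We show that $\sigma(d/r)=O(\log^3r)$ for almost all $d\in(\mathbb Z/r)^\times$. Suppose that $a_{j+1}>X$ for some $j$. By the last formula, $n=q_j<r$ satisfies
\[0<\|nd/r\|<\frac1{Xn}.\]
Fix $n$ and put $c=\gcd(n,r)$. As $d$ runs through $\mathbb Z/r$, the product $nd$ takes each multiple of $c$ exactly $c$ times. So at most $2r/(Xn)$ classes $d$ satisfy these inequalities. Summing over $n$, at most $2r(1+\log r)/X$ classes prime to $r$ have some $a_i>X$.

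Take $X=\log^2r$. The number of exceptions is then $O(r/\log r)$, which is negligible because $\#(\mathbb Z/r)^\times\gg r/\log\log r$. Since $q_1\geq2$ and $q_{j+2}\geq2q_j$, we have $\ell\leq2\log_2r$. All the other classes therefore satisfy $\sigma\leq2(X+2)\log_2r$.

\end{document}
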